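# Bonnet tori in every pair of regular homotopy classes

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that any two immersed tori in Euclidean three-space are regularly homotopic to the two members of a real analytic Bonnet pair. The pair can be chosen uniformly close to the given tori and with arbitrarily large mean curvature. In particular, Bonnet mates need not be regularly homotopic.

We also prove that neither member of a Bonnet pair of tori can be embedded. An embedded torus is determined by its metric and mean curvature among all immersions, even of its universal cover.

## 1. Introduction

The metric and the mean curvature of a surface in $\mathbb R^3$ fix both principal curvatures and leave only the principal directions open. Two non-congruent immersions of an oriented surface that share these data form a *Bonnet pair*. Lawson and Tribuzy [14] showed that there are no Bonnet pairs of spheres. Bobenko, Hoffmann and Sageman-Furnas [3] found the first compact pairs, which are real analytic tori.

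How different can the two members of such a pair be?

Immersions of a torus fall into four regular homotopy classes. Up to reparametrization there are two, and only one of these contains embeddings [15]. In the examples of [3], the rotation between corresponding tangent frames lifts to a single-valued unit quaternion. This forces the two members into the same class.

**Problem 1.** Which pairs of regular homotopy classes of immersed tori contain a Bonnet pair?

The examples of [3] also intersect themselves, and Question 1 of that paper asks whether both members can be embedded. One may ask for less.

**Problem 2.** Can one member of a Bonnet pair of tori be embedded?

We solve both problems. All sixteen pairs of classes occur, and the two shapes can be prescribed independently up to a small error.

**Main Theorem 1.** *Let $g^+,g^-:T^2\to\mathbb R^3$ be smooth immersions and let $\varepsilon>0$. There are real analytic immersions $f^+,f^-:T^2\to\mathbb R^3$ with the following properties.*

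1. *They have the same metric and the same mean curvature $H$, and their images are not related by an isometry of $\mathbb R^3$.*
2. *$f^+$ is regularly homotopic to $g^+$, and $f^-$ is regularly homotopic to $g^-$.*
3. *$|f^\pm-g^\pm|<\varepsilon$ and $|H|>1/\varepsilon$ everywhere.*

This contains both main theorems of [3]. Even if $g^\pm$ are embeddings, however, self-intersections are unavoidable.

**Main Theorem 2.** *Let $f^+:\mathbb R^2\to\Sigma$ be the universal covering of a smooth embedded torus $\Sigma\subset\mathbb R^3$. Every immersion $f^-:\mathbb R^2\to\mathbb R^3$ with the same metric and mean curvature is congruent to $f^+$. In particular, neither member of a Bonnet pair of tori has an embedded image.*

**Remark 1.** Main Theorem 1 fails for spheres by [14]. Uniform approximation cannot be improved to $C^1$ approximation, since a $C^1$ limit of isometric pairs is an isometric pair. Higher genus and constant mean curvature are not settled here; see Section 8.

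### 1.1 Background

Three lines of earlier work enter.

1. **Isothermic surfaces.** Kamberov, Pedit and Pinkall [12] described Bonnet pairs locally by isothermic surfaces, following Bianchi. Bobenko [2] observed that pairs with different spin structures would correspond to isothermic tori in $\mathbb RP^3$ that do not lift to $S^3$. We use the formulation of Burstall, Hoffmann, Pedit and Sageman-Furnas [5], in which both members are projections of a primitive of the retraction form.

2. **Integrable systems.** The pencil of flat connections and its dressing by simple factors come from [4, 19]. Polynomial Killing fields and polynomial conserved quantities go back to [16, 6]. We use Pöschel's approximation by finite gap potentials [17]; Klein and Kilian [13] combined a similar approximation with closing conditions for curves. The idea of closing a torus by means of a free function comes from [3]. We treat that function as a control.

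3. **Uniqueness.** Sufficient conditions for a compact surface to have no mate are given in [11]. For a mean convex embedded surface and a mate with the same spin structure, uniqueness follows from the spinorial inequality of Hijazi and Montiel [8]. Our Lemma 5 is an energy argument of that kind. The new step in Main Theorem 2 produces a single-valued spinor from a mate with arbitrary holonomy.

### 1.2 Outline of the construction

Both members of our pairs are linear projections of one map $F$ into $\mathfrak{so}(4,1)$, which we call a potential (Section 2). It has a frame $\Gamma(\cdot\,;t)$ for each $t\in\mathbb C$.

- Dressing at suitable small parameters $t_j$ changes $F$ by approximately a sum of terms, each depending on one frame $\Gamma(\cdot\,;t_j)$ (Section 3).
- For an explicit family of model frames, such sums approximate every periodic map (Section 4).
- There are potentials that are uniformly small and whose frames follow the models, with exactly the same periods (Section 5). We construct one coordinate curve of finite type and move it by a finite dimensional control system.

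The potentials close up only modulo the antipodal map of $S^3$. This separates the regular homotopy classes of the two members (Section 6). Section 7 proves Main Theorem 2 and needs only Lemma 1 from the earlier sections.

## 2. Bonnet pairs from potentials

### 2.1 Quaternionic description

Identify $\mathbb R^3$ with $\operatorname{Im}\mathbb H$. Normals are determined by the orientation.

**Lemma 1** ([12])**.** *Let $f^\pm$ be immersions with $df^-=\bar T\,df^+\,T$, where $T$ takes values in the unit quaternions. Then $f^\pm$ have the same mean curvature if and only if $df^+\wedge dT=0$.*

*Proof.* Use conformal coordinates $(u,v)$, and put $f=f^+$ and $\omega=dT\,\bar T$. Then $f^-_{ij}=\bar T(f_{ij}+2f_j\times\omega_i)T$. Symmetry in $i,j$ says that $f_u\omega_v-f_v\omega_u$ has zero imaginary part. The mean curvatures agree exactly when $f_u\times\omega_u+f_v\times\omega_v$ has zero normal component. This says that the real part vanishes too. ∎

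### 2.2 Potentials

Let $\mathbb R^{4,1}=\mathbb Re_0\oplus\mathbb H$, with $e_0$ timelike and $(e_1,e_2,e_3,e_4)=(1,\mathbf i,\mathbf j,\mathbf k)$. Identify $\mathfrak{so}(4,1)$ with bivectors by
$$(a\wedge b)c=\langle a,c\rangle b-\langle b,c\rangle a .$$
Norms in estimates are Euclidean. Let $\sigma_i$ be the reflection in $e_i^\perp$. A bivector $X$ satisfies $\operatorname{Ad}(\sigma_i)X=-X$ exactly when $X\wedge e_i=0$.

Define linear maps $\pi^\pm:\mathfrak{so}(4,1)\to\operatorname{Im}\mathbb H$ by
$$\pi^+(a\wedge b)=\operatorname{Im}(b\bar a),\qquad \pi^-(a\wedge b)=\operatorname{Im}(\bar ab),\qquad \pi^\pm(e_0\wedge a)=0\qquad(a,b\in\mathbb H).$$
Together they identify $\mathfrak{so}(4)$ with $\mathbb R^3\times\mathbb R^3$.

**Definition 1.** A *null frame* is a pair $(p\wedge a,\,p\wedge b)$, where $p$ is future null and $a,b$ are orthonormal and orthogonal to $p$. A *potential* is a smooth map $F:\mathbb R^2\to\mathfrak{so}(4,1)$ such that $(F_u,F_v)$ is everywhere a null frame.

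**Proposition 1** (cf. [5])**.** *If $F$ is a potential, then $f^\pm=\pi^\pm F$ are conformal immersions with the same metric and mean curvature.*

*Proof.* Write $p=\rho(e_0+T)$ with $|T|=1$. Modulo $p$ we may take $a,b\in\mathbb H$, orthogonal to $T$. Then $dF=(e_0+T)\wedge\alpha$ with $\alpha=\rho(a\,du+b\,dv)$, and
$$df^+=\alpha\bar T,\qquad df^-=\bar T\alpha=\bar T\,df^+\,T. \tag{1}$$
Both metrics equal $\rho^2(du^2+dv^2)$. The $e_0$-component of $d(dF)=0$ gives $0=d\alpha=-df^+\wedge dT$, so Lemma 1 applies. ∎

The two entries of a null frame commute. Hence $d+t\,dF$ is flat for every $t\in\mathbb C$, and we define the *frame* of $F$ by
$$d\Gamma=-t\,dF\;\Gamma,\qquad \Gamma(0,0;t)=I.$$

### 2.3 Regular homotopy classes

For an immersion $g$ of $\mathbb R^2/\Lambda'$, orthonormalizing $(g_x,g_y)$ gives a map to $SO(3)$. It induces a homomorphism
$$s(g):\Lambda'\to\pi_1SO(3)=\mathbb Z_2,$$
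which does not depend on the choice of linear coordinates. By the Smale–Hirsch theorem [9] and $\pi_2SO(3)=0$, two immersions are regularly homotopic exactly when they have the same $s$.

## 3. Dressing

Call a line $L\subset\mathbb R^{4,1}\otimes\mathbb C$ *elliptic* if it is spanned by $b_1-ib_2$ with $b_1,b_2$ real, spacelike and orthonormal. Elliptic lines form an open subset of the null lines. Put $J_L=b_1\wedge b_2$. This element acts by $i$ on $L$, by $-i$ on $\bar L$, and by zero on $(L\oplus\bar L)^\perp$.

**Proposition 2.** *Let $c_1,\dots,c_m$ be non-zero real numbers, $\mathcal K$ a compact set of elliptic lines, and $\varepsilon>0$. There are $t_1,\dots,t_m\in\mathbb C$, with all $t_j,\bar t_j$ distinct, that have the following property.*

*Let $F$ be a potential, and let $L_j^0$ be lines such that each $L_j=\Gamma(\cdot\,;t_j)L_j^0$ takes values in $\mathcal K$. Then there is a potential $\hat F$ with*
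$$\Big|\hat F-F-\sum_jc_jJ_{L_j}\Big|<\varepsilon,\qquad d\hat F=\operatorname{Ad}(D)\,dF .$$
*Here $D$ is a product of rotations $\exp(\theta_jJ_j)$ with constant $\theta_j$. Both $\hat F-F$ and the $J_j$ are fixed real analytic, Lorentz equivariant functions of $(L_1,\dots,L_m)$.*

*Proof.* First let $L$ be a field of elliptic lines that is parallel for $d+t\,dF$ at $t=1/z$, where $z\notin\mathbb R$. Let $D(t)$ act on $L$, $(L\oplus\bar L)^\perp$, $\bar L$ by $\varphi$, $1$, $\varphi^{-1}$ respectively, where
$$\varphi(t)=\frac{1-zt}{1-\bar zt}.$$
Conjugate the connection by $D(t)$ and write it in blocks. The diagonal blocks do not change. The blocks between $L$ and $\bar L$ vanish because the connection is metric.

The blocks $L\to(L\oplus\bar L)^\perp\to\bar L$ are multiplied by $\varphi^{-1}$. They vanish at $t=1/z$, where $L$ and $L^\perp$ are parallel. Likewise the opposite blocks are multiplied by $\varphi$ and vanish at $t=1/\bar z$.

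The new connection is therefore entire in $t$. It equals $d$ at $t=0$ and has a simple pole at infinity, so it has the form $d+t\hat\eta$. Expanding at $\infty$ and at $0$ gives
$$\hat\eta=\operatorname{Ad}(D(\infty))\,dF=d\big(F+2\operatorname{Im}z\;J_L\big).$$
Since $D(\infty)=\exp(\theta J_L)$ with $e^{i\theta}=z/\bar z$, the map $F+2\operatorname{Im}z\,J_L$ is a potential.

Now put $1/t_j=z_j=jR+ic_j/2$ and apply this step $m$ times. At step $j$ use the parallel line
$$L_j'=D_{j-1}(t_j)\cdots D_1(t_j)L_j.$$
For $k<j$ we have $\varphi_k(t_j)=(z_j-z_k)/(z_j-\bar z_k)\to1$ as $R\to\infty$. By induction, $L_j'\to L_j$ uniformly for $(L_1,\dots,L_m)\in\mathcal K^m$. For large $R$ all steps are thus defined, and $\hat F=F+\sum c_jJ_{L_j'}$ has the stated properties. ∎

## 4. Model frames

Put
$$h(x,y)=\exp(\pi x\,e_3\wedge e_4+\pi y\,e_1\wedge e_2),\qquad \Lambda=\mathbb Z(1,1)+\mathbb Z(1,-1).$$
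For $\gamma\in\Lambda$ the map $h(\gamma)$ fixes $e_0$ and acts on $\mathbb H$ by $\pm1$. Hence
$$\pi^\pm\circ\operatorname{Ad}h(\gamma)=\pi^\pm\qquad(\gamma\in\Lambda).\tag{2}$$

**Definition 2.** A *model frame* is a map
$$G(x,y)=h(x,y)\exp(\alpha xB+\beta yA),\qquad A=e_1\wedge n,$$
where $\alpha,\beta\in\mathbb R$ and $(n,B)$ is either $(e_2,\,e_3\wedge e_4)$ or $(e_3,\,e_4\wedge e_2)$.

**Lemma 2.** *Let $\Lambda'\subset\Lambda$ have finite index. Every continuous $\Lambda'$-periodic map $\mathbb R^2\to\mathfrak{so}(4)$ is a uniform limit of finite sums $\sum c_jJ_{G_jL_j^0}$. Here the $G_j$ are model frames, and $L_j^0\subset\mathbb H\otimes\mathbb C$ is an elliptic line fixed by $\exp(\alpha_j\gamma_1B_j+\beta_j\gamma_2A_j)$ for all $\gamma\in\Lambda'$.*

*Proof.* We have $J_{GL}=\operatorname{Ad}(G)J_L$, and $\operatorname{Ad}h$ is $\Lambda$-periodic on $\mathfrak{so}(4)$. So we may drop the factor $h$.

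Under $(\pi^+,\pi^-)$, the elements $J_L$ with $L\subset\mathbb H\otimes\mathbb C$ fill $S^2\times S^2$. The map $\exp(\alpha xB+\beta yA)$ rotates the two factors about the axis $n$ by the angles $\alpha x+\beta y$ and $\alpha x-\beta y$.

Let $\theta$ be a linear form with $\theta(\Lambda')\subset2\pi\mathbb Z$. Take $\alpha x+\beta y=\pm\theta$ and $J_L=(\zeta,\pm n)$, with $\zeta\perp n$ and independent signs. These lines have the required invariance. Linear combinations of the four resulting maps give $(\cos\theta\;\zeta,\,0)$ and $(\sin\theta\;n\times\zeta,\,0)$.

Using both axes $n$, we obtain all trigonometric polynomials in the first factor. The choice $\alpha x-\beta y=\pm\theta$ does the same for the second. ∎

## 5. Potentials with prescribed frames

This section proves the following statement.

**Theorem 3.** *Let $G_1,\dots,G_m$ be model frames, let $t_j,\bar t_j$ be distinct, and let $\delta>0$. There are an analytic potential $F$ with $F(0,0)=0$ and analytic increasing diffeomorphisms $u(x)$, $v(y)$ such that, with $\Gamma_j=\Gamma(\cdot\,;t_j)$ and as functions of $(x,y)$:*

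1. *$|F|<\delta$ and $|\Gamma_j-G_j|<\delta$ on $\mathbb R^2$.*
2. *For $\gamma\in\mathbb Z^2$,*
$$F(\cdot+\gamma)=\operatorname{Ad}(h(\gamma))F,\qquad \Gamma_j(\cdot+\gamma)=h(\gamma)\,\Gamma_j\exp(\alpha_j\gamma_1B_j+\beta_j\gamma_2A_j).$$
3. *$F(x,-y)=\operatorname{Ad}(\sigma_1)F(x,y)$.*

The construction gives one such potential for each sufficiently large integer $N$. We use this freedom in Section 6.

### 5.1 Following a path by controls

We recall two standard facts from control theory [1]. Let $W_1,\dots,W_k$ be smooth vector fields on a manifold $O$ whose iterated brackets span every tangent space. A *control* $c$ determines the trajectory of $\sum c_iW_i$ from a given initial point.

**Lemma 3.** *Let $q:[0,1]\to O$ be continuous and $\delta>0$.*

*(a) There are a closed coordinate ball $\mathbb B$ centered at $q(1)$ and a continuous family of smooth controls $c^\tau$, $\tau\in\mathbb B$, all vanishing near $0$ and $1$, such that the trajectory of $c^\tau$ from $q(0)$ stays within $\delta$ of $q$ and ends at $\tau$.*

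*(b) Let $c^{\tau,N}$ be uniformly bounded controls, continuous in $\tau$, with $\int_0^xc^{\tau,N}\to\int_0^xc^\tau$ uniformly in $(x,\tau)$. Then their trajectories converge uniformly. For every large $N$, one of them ends at $q(1)$.*

*Proof.* (a) By the Chow–Rashevskii theorem, any two points of a connected open set are joined inside it by a chain of flow segments of the $W_i$. Subdividing $q$ gives a chain that follows $q$ and ends at $q(1)$.

Starting at $q(1)$, there is an arbitrarily short chain of $\dim O$ segments whose endpoint is a local diffeomorphism of the durations. Indeed, while the endpoint sweeps out a submanifold of lower dimension, some $W_i$ fails to be tangent to it somewhere. Append this chain with variable durations, and then its inverse with fixed durations. Traverse each segment with a bump function as control.

(b) The trajectories are equicontinuous, and every limit solves the limiting integral equation. The endpoint maps thus converge uniformly to the identity of $\mathbb B$, and Brouwer's theorem applies. ∎

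### 5.2 A curve of finite type between two mirrors

For a polynomial $X=\sum_{k\le d}X_kt^k$ with coefficients in $\mathfrak{so}(4,1)$, consider the ordinary differential equation
$$X_v=-t[X_d,X].\tag{3}$$
Along a solution put $F=\int_0^vX_d$, and solve $\Gamma_v=-tX_d\Gamma$ with $\Gamma(0)=I$. Then $X=\operatorname{Ad}(\Gamma)X(0)$. Write $V=e_1^\perp$.

**Proposition 3.** *For each $\delta>0$ there are a solution $X$ of (3) on an interval $[0,\ell]$ and an odd analytic diffeomorphism $v(y)$ with $v(y+1)=v(y)+2\ell$, such that the following hold.*

*(a) $X(0)=\xi^0\wedge e_1$, where $\xi^0\in V[t]$ has no complex zero. Its leading coefficient $p_*$ is a positive multiple of $e_0+e_3$, and $\langle p_*,\xi^0_{d-1}\rangle=1$. Moreover $X(\ell)\wedge e_2=0$.*

*(b) For $0\le y\le\frac12$ we have $|F|<\delta$ and $|\Gamma(v(y);t_j)-G_j(0,y)|<\delta$. At the endpoint, $F(\ell)=0$ and $\Gamma(\ell;t_j)=G_j(0,\frac12)$.*

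*(c) $e_2\wedge\xi^0\equiv0\pmod{t^2}$, and $n_j\wedge\xi^0(t_j)=0$ for all $j$.*

*Proof.* We work in $\mathbb R^{3,1}=e_4^\perp$. A *cone curve* is a spacelike curve $p$ in the future light cone. It defines $F=\int p\wedge dp$ and a frame $\Gamma=I-tF+O(t^2)$.

*Step 1: smooth curves.* Let $P=t^2\prod_j(t-t_j)^2(t-\bar t_j)^2$. The class of $\Gamma$ modulo $P$ lies in the Lie group
$$K=\{\kappa\in SO(3,1)(\mathbb R[t]/P):\ \kappa(0)=I\}.$$
By the Chinese remainder theorem, a point of $K$ consists of $F$ and of the $1$-jets of $\Gamma$ at the $t_j$. The Lie algebra of $K$ is generated by $t\,\mathfrak{so}(3,1)$, because $\mathfrak{so}(3,1)$ is perfect.

Apply Lemma 3(a) to the system $\kappa_y=-t\,c\,\kappa$, with $c\in\mathfrak{so}(3,1)$ and $0\le y\le\frac12$, and to the path
$$F=0,\qquad \Gamma\equiv h(0,y)\exp\big((\beta_j+t-t_j)yA_j\big)\pmod{(t-t_j)^2}.\tag{4}$$
We obtain controls $c^\tau$, $\tau\in\mathbb B$.

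The elements $(e_0+T)\wedge a$, with $T\in S^2$ and $a\in T_TS^2$, span $\mathfrak{so}(3,1)$. Choose a $1$-periodic immersed curve $T(\phi)$ in $S^2$ such that $Z=(e_0+T)\wedge T'$ passes through a positive and a negative multiple of each element of a basis. The integrals $\int_0^1rZ$ with $r>0$ form a dense convex cone, which is therefore the whole Lie algebra. So there are smooth periodic functions $r_0>0$ and $r_1,\dots,r_6$ with $\int r_0Z=0$ and with $\int r_iZ$ the given basis.

Fix a large constant $\lambda$. For even $M$ set
$$p(y)=M^{-1/2}\Big(\lambda r_0(My)+\sum_ic_i^\tau(y)\,r_i(My)\Big)^{1/2}\big(e_0+T(My)\big).$$
Then $p\wedge p_y$ is bounded, and its primitives converge uniformly to those of $c^\tau$ as $M\to\infty$.

Near both ends, $p=M^{-1/2}p_0(My)$ for a fixed closed cone curve $p_0$. In the first and last period, replace $p_0$ by cone curves that do not depend on $M$ or $\tau$.

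- The first starts at $e_0+e_3$ with unit tangent $e_1$.
- The last ends with unit tangent $\tau'$. It depends continuously on $\tau'$ in a small closed ball $\mathbb B'$ of unit vectors around $e_2$.

These changes do not affect the convergence. Fix a large $M$. By Lemma 3(b), the curves follow (4) closely, and the map
$$(\tau,\tau')\longmapsto(\text{final value of }\kappa,\ \text{final unit tangent})\tag{5}$$
is as close as we wish to the identity of $\mathbb B\times\mathbb B'$.

*Step 2: Hill's equation.* Parametrize each curve by arc length $v\in[0,\ell]$. Let $\nu$ be a unit normal to $p,p_v,p_{vv}$. Let $\hat p$ be the null vector orthogonal to $p_v$ and $\nu$ with $\langle p,\hat p\rangle=1$. Let $\Phi(v)$ carry the initial value $(p_*,e_1,\nu_*,\hat p_*)$ of $(p,p_v,\nu,\hat p)$ to its value at $v$.

Both $p_{vv}+\hat p$ and $\nu_v$ are multiples of $p$. Under $\mathfrak{so}(3,1)\cong\mathfrak{sl}(2,\mathbb C)$ this gives
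$$\Phi^{-1}\Phi_v=E_-+UE_+,\qquad E_+=p_*\wedge e_1=\begin{pmatrix}0&-\frac12\\0&0\end{pmatrix},\qquad E_-=\hat p_*\wedge e_1=\begin{pmatrix}0&0\\1&0\end{pmatrix},$$
with a complex function $U$. Also $p\wedge p_v=\operatorname{Ad}(\Phi)E_+$. Conversely, these formulas define $\Phi$, $F$ and $\Gamma$ for every $U\in L^2$, continuously in $U$.

The map $\operatorname{Ad}\sigma_1$ is antilinear and negates $E_\pm$. Extend $U$ to a $2\ell$-periodic function with $U(-v)=\overline{U(v)}$. By Lemma 6 in the Appendix, we may perturb the whole family slightly, continuously in $(\tau,\tau')$ and keeping this symmetry, so that
$$\tilde X_v=[\tilde X,\;E_-+(U+t)E_+]\tag{6}$$
has a non-zero $2\ell$-periodic solution that is polynomial in $t$.

The map (5) is still close to the identity. By Brouwer's theorem, some member of the perturbed family ends exactly at the endpoint of (4) and has $\Phi(\ell)e_1=e_2$. Fix this member.

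Extend its arc length function $v(y)$ so that it is odd and $v(y+1)=v(y)+2\ell$. Convolution with a narrow Gaussian makes $v(y)$ an analytic diffeomorphism. This gives (b).

*Step 3: the polynomial.* Let $d$ be the degree of $\tilde X$. The coefficient of $t^{d+1}$ in (6) shows that $\tilde X_d=\mu E_+$. The coefficient of $t^d$ shows that $d\ge1$ and that the $E_-$-component of $\tilde X_{d-1}$ is $\mu$.

The polynomial $\operatorname{tr}\tilde X^2$ does not depend on $v$, and its coefficient of $t^{2d-1}$ is $-\mu^2$. So $\mu$ is a non-zero constant, and we normalize $\mu=1$.

The polynomial $-\operatorname{Ad}(\sigma_1)\tilde X(-v)$ is another periodic solution with the same leading coefficient. After averaging the two, $\tilde X\wedge e_1=0$ at $v=0$ and at $v=\ell$. Then $X=\operatorname{Ad}(\Phi)\tilde X$ solves (3) and has $X_d=p\wedge p_v$. Dividing $X$ by the monic greatest common divisor of the components of $\xi^0$ gives (a).

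Finally, $X(\ell)\wedge e_2=0$ means that $w\wedge\xi^0\wedge e_1=0$, where $w=\Gamma(\ell;t)^{-1}e_2$. By (4) we have $w\equiv e_2\pmod{t^2}$, and
$$w\equiv\cos\tfrac{\beta_j+t-t_j}{2}\;e_1-\sin\tfrac{\beta_j+t-t_j}{2}\;n_j\pmod{(t-t_j)^2}.$$
The sine has at most a simple zero at $t_j$. This proves (c). ∎

### 5.3 Moving the initial point in its mirror

Let $\mathcal Q$ be the analytic manifold of tuples $(\xi,F,\Gamma_1,\dots,\Gamma_m)$ as follows.

- $F\in\mathfrak{so}(V)$ and $\Gamma_j\in SO(V\otimes\mathbb C)$.
- $\xi\in V[t]$ has degree $d$. Its leading coefficient is $p=\rho(e_0+T)$, with $\rho>0$ and $T\ne\pm e_2$ a unit vector, and $\langle p,\xi_{d-1}\rangle=1$.

Let $a_1(T),a_2(T)$ be an analytic orthonormal tangent frame on this twice punctured sphere, equivariant under the rotations $h(x,0)$. Put $Y_i=p\wedge a_i$ and
$$\mathcal A_\xi=\{C\in t\,\mathfrak{so}(V)[t]:\ \deg(C\xi)\le d\}.$$
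Each $C\in\mathcal A_\xi$ defines a tangent vector
$$W_C=\big(C\xi,\ -C'(0),\ C(t_1)\Gamma_1,\dots,C(t_m)\Gamma_m\big),$$
since it preserves $\langle\xi,\xi\rangle$. Let $W_i$ be the vector field given by $C_i=-tY_i$.

**Lemma 4.** *At every point, the iterated brackets of $W_1,W_2$ span $\{W_C:C\in\mathcal A_\xi\}$.*

*Proof.* For analytic sections $C,C^\sharp$ of $\mathcal A$ we have $[W_C,W_{C^\sharp}]=W_{C*C^\sharp}$, where
$$C*C^\sharp=W_C(C^\sharp)-W_{C^\sharp}(C)+[C^\sharp,C]$$
is again a section.

Complete $p,a_1,a_2$ by the null vector $\hat p\perp a_1,a_2$ with $\langle p,\hat p\rangle=1$. Give $t,p,a_i,\hat p$ the weights $2,-1,0,1$, and extend additively to polynomial vectors and bivectors. The part of highest weight of $\xi$ is $t^{d-1}(tp+\hat p)$.

Put $b=tp-\hat p$, and let $a$ denote a vector in the span of $a_1,a_2$. The part of highest weight of a non-zero $C\in\mathcal A_\xi$ has one of the forms
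$$tp\wedge a\quad(\text{weight }1),\qquad \lambda\,t^ka_1\wedge a_2\quad(\text{weight }2k),\qquad t^k\,b\wedge a\quad(\text{weight }2k+1),\tag{7}$$
with $k\ge1$. Indeed, any other homogeneous element that is divisible by $t$ produces a term of degree $d+k$ in $C\xi$. By induction on the weight, it suffices to realize all of (7) as leading parts of combinations of brackets.

Weight $1$ is given by $C_1,C_2$. Along $W_i$ we have $\dot p\equiv-a_i\pmod p$. So the frame $(p,a_1,a_2,\hat p)$ moves by $-\hat p\wedge a_i$ plus terms of weight at most $0$. It follows that $C_1*C_2$ has leading part $2t\,a_1\wedge a_2$.

Now let $C$ have weight $w\ge2$ and leading part $C^{\rm top}$. The term $W_C(C_i)$ has weight at most $2$, and differentiating coefficients does not raise the weight. Hence the part of weight $w+1$ of $C_i*C$ is $[b\wedge a_i,\,C^{\rm top}]$. The identities
$$[b\wedge a_1,a_1\wedge a_2]=-b\wedge a_2,\qquad [b\wedge a_2,a_1\wedge a_2]=b\wedge a_1,\qquad [b\wedge a_1,b\wedge a_2]=-2t\,a_1\wedge a_2$$
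now produce all of (7). ∎

The one-parameter group
$$S_x(\xi,F,\Gamma_j)=\big(h(x,0)\xi,\ \operatorname{Ad}(h(x,0))F,\ h(x,0)\,\Gamma_j\exp(\alpha_jxB_j)\big)$$
preserves $W_1$ and $W_2$. Let $q_0=(\xi^0,0,I,\dots,I)$.

**Proposition 4.** *Let $\delta'>0$. For every large $N$ there is a positive $1$-periodic analytic function $r$, bounded independently of $N$, such that the solution of*
$$q_x=r(x)\,(\cos\phi\;W_1+\sin\phi\;W_2),\qquad \phi=2\pi Nx,\qquad q(0)=q_0\tag{8}$$
*stays within $\delta'$ of $S_xq_0$ on $[0,1]$ and satisfies $q(x+1)=S_1q(x)$.*

*Proof.* Let $*$ be the Hodge star of $V$. The polynomial $*(e_0\wedge\xi^0)$ annihilates $\xi^0$. By Proposition 3(a) and (c), it is a non-zero multiple of $B_j$ at $t_j$, and an invertible multiple of $e_3\wedge e_4$ modulo $t^2$.

By interpolation there is a real polynomial $\mu$ such that
$$C=\pi\,e_3\wedge e_4+\mu(t)*(e_0\wedge\xi^0)$$
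vanishes modulo $t^2$ and satisfies $C(t_j)=\pi\,e_3\wedge e_4+\alpha_jB_j$. Then $C\in\mathcal A_{\xi^0}$, and $W_C$ is the initial velocity of $S_xq_0$.

By Lemma 4 this velocity is a linear combination of brackets at $q_0$. The brackets are $S_x$-invariant, so $S_xq_0$ is an integral curve of that same combination. By the orbit theorem for analytic vector fields [1, Chapter 5], the orbit $O$ of $q_0$ under $W_1,W_2$ is an immersed submanifold whose tangent spaces are spanned by the brackets. Thus $S_xq_0$ is a smooth path in $O$.

Apply Lemma 3(a) to this path. Let $(\tilde c_1,\tilde c_2)$ be the $N$-th Fejér mean of $c^\tau$, and put
$$r=r_0+2\tilde c_1\cos\phi+2\tilde c_2\sin\phi$$
with a large constant $r_0$. The controls $r(\cos\phi,\sin\phi)$ satisfy the hypothesis of Lemma 3(b). So some $\tau$ gives $q(1)=S_1q_0$. The equation is $1$-periodic and $S_1$-invariant, hence $q(x+1)=S_1q(x)$. ∎

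### 5.4 Proof of Theorem 3

Take the solution of (8), put $u=\int_0^xr$, and set
$$X(u,0)=\xi\wedge e_1,\qquad Y(u,0)=\cos\phi\;Y_1+\sin\phi\;Y_2 .$$
Extend these in $v$ by
$$X_v=-t[X_d,X],\qquad Y_v=[X_{d-1},Y].\tag{9}$$
For $0\le x\le1$, the initial value $X(u,0)$ is close to $\operatorname{Ad}(h(x,0))X(0)$. If $\delta'$ is small, the solution therefore exists on $[0,\ell]$ and stays close to the rotated solution of Proposition 3. For other $x$ it exists by periodicity.

*The potential.* We have $(X_d)_v=[X_{d-1},X_d]$. So $X_d$ and $Y$ are both transported by $\operatorname{Ad}\Theta$, where
$$\Theta_v=X_{d-1}\Theta,\qquad\Theta(u,0)=I.$$
In particular $(Y,X_d)$ remains a null frame.

The polynomial $\Xi=X_u+t[Y,X]$ has degree at most $d$, and $\Xi_d=(X_d)_u-Y_v$. Using $[Y,X_d]=0$, one finds
$$\Xi_v=-t[\Xi_d,X]-t[X_d,\Xi].$$
This equation is linear in $\Xi$, and $\Xi=0$ at $v=0$ by (8). So $\Xi=0$ everywhere. Thus $Y\,du+X_d\,dv$ is closed, and its primitive $F$ with $F(0,0)=0$ is an analytic potential. Along $v=0$, this $F$ and its frames $\Gamma_j$ are the corresponding components of $q$.

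*The second mirror.* Along $v=\ell$ put $\Omega=X\wedge e_2$. From $\Xi=0$ we get
$$\Omega_u=-t\,Y\cdot\Omega+t\,X\wedge Ye_2 .$$
The map $Y$ annihilates the plane of the bivector $X_d$. Hence $|Ye_2|\le\mathrm{const}\cdot|X_d\wedge e_2|$ locally uniformly. Since $\Omega=0$ at $u=0$, Gronwall's inequality gives $\Omega=0$ and $Ye_2=0$ for all $u$.

*Reflections.* We now have $\operatorname{Ad}(\sigma_i)(X,Y)=(-X,Y)$, with $i=1$ on $v=0$ and $i=2$ on $v=\ell$. The system (9) is invariant under reversing $v$ and replacing $(X,Y)$ by $\operatorname{Ad}(\sigma_i)(-X,Y)$. So the solution extends analytically to all $v$.

Since $F$ vanishes at $(x,y)=(0,0)$, $(0,\frac12)$ and $(1,0)$, we obtain
$$F(x,-y)=\operatorname{Ad}(\sigma_1)F,\qquad F(x,1-y)=\operatorname{Ad}(\sigma_2)F,\qquad F(x+1,y)=\operatorname{Ad}(h(1,0))F .$$
Under each of these three motions, $\Gamma_j$ is multiplied on the left by the displayed matrix and on the right by a constant. The same holds for $G_j$, whose right factors are $\sigma_1$, $\sigma_1\exp(\beta_jA_j)$ and $\exp(\alpha_jB_j)$. The constants agree, because $\Gamma_j=G_j$ at the three points above. As $\sigma_2\sigma_1=h(0,1)$, this proves statements 2 and 3.

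*Estimates.* On $[0,1]\times[0,\frac12]$, the map $F$ is close to $0$ and $\Gamma_j$ is close to
$$\big(h(x,0)\,G_j(0,y)\,h(x,0)^{-1}\big)\,h(x,0)\exp(\alpha_jxB_j)=G_j(x,y).$$
The errors are as small as we wish if we choose first the $\delta$ of Proposition 3, and then $\delta'$, small enough. All the left and right factors above are orthogonal, so the estimates extend to $\mathbb R^2$. ∎

## 6. Bonnet tori in prescribed regular homotopy classes

We now prove Main Theorem 1. After scaling $g^-$ by a factor close to $1$, we may assume that the images of $g^\pm$ have different diameters. We may also assume that $4\varepsilon$ is less than the difference. The images of $f^\pm$ will then have different diameters too.

*The lattice.* Define $\vartheta:\Lambda\to\mathbb Z_2^2$ by $\vartheta(1,1)=(1,0)$ and $\vartheta(1,-1)=(0,1)$. Every $2\times2$ matrix over $\mathbb Z_2$ lifts to an integer matrix with non-zero determinant. So we can identify $T^2$ linearly with $\mathbb R^2/\Lambda'$, for a sublattice $\Lambda'\subset\Lambda$, in such a way that
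$$(s(g^+),s(g^-))=\vartheta|_{\Lambda'}.\tag{10}$$

*The approximation.* Regard $(g^+,g^-)$ as a map into $\mathfrak{so}(4)$. Make the following choices in order.

1. Approximate this map by $\sum c_jJ_{G_jL_j^0}$, using Lemma 2.
2. Choose the $t_j$ by Proposition 2, with $\mathcal K$ a compact neighborhood of the set of elliptic lines in $\mathbb H\otimes\mathbb C$.
3. Choose $F$ by Theorem 3, with $\delta$ small.

Then $L_j=\Gamma_jL_j^0$ is close to $G_jL_j^0$, so the dressed potential $\hat F$ is defined. With all errors small enough, $f^\pm=\pi^\pm\hat F$ satisfy $|f^\pm-g^\pm|<\varepsilon$.

For $\gamma\in\Lambda'$ we have $L_j(\cdot+\gamma)=h(\gamma)L_j$, and hence $\hat F(\cdot+\gamma)=\operatorname{Ad}(h(\gamma))\hat F$. By (2), the maps $f^\pm$ descend to $T^2$. By Proposition 1 they are analytic immersions with the same metric and mean curvature.

*The regular homotopy classes.* Shrinking the angles $\theta_j$ of Proposition 2 to zero deforms $(\hat F_u,\hat F_v)$ into $(F_u,F_v)$ through equivariant null frames. Therefore $s(f^\pm)=s^\pm|_{\Lambda'}$, where $s^\pm=s(\pi^\pm F)$ is defined on all of $\Lambda$.

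For $\gamma=(1,\pm1)$, the map $T$ of the potential $F$ satisfies $T(\cdot+\gamma)=-T$. So (1) gives
$$s^-(\gamma)=s^+(\gamma)+1.$$
Also $\pi^+\circ\operatorname{Ad}\sigma_1=-\pi^-$, so statement 3 of Theorem 3 gives
$$s^+(1,-1)=s^-(1,1).$$
It follows that $(s^+,s^-)=\vartheta$ as soon as $s^+(1,1)=1$.

Compute $s^+(1,1)$ along the path from $(0,0)$ through $(1,0)$ to $(1,1)$. On the second leg, the tangent frame does not depend on $N$. On the first leg it is the frame given by $(Y_1,X_d)$, turned $N$ full times about its second vector. The path of untwisted frames stays close to a fixed path and has the same endpoints. Thus
$$s^+(1,1)=\mathrm{const}+N\pmod 2.$$
Choose the parity of $N$ so that this equals $1$. By (10), $f^\pm$ is regularly homotopic to $g^\pm$.

*The mean curvature.* On a fundamental domain of $\Lambda'$, the maps $X$, $\Theta$, $\Gamma_j$ and $D$ stay in compact sets that do not depend on $N$. So do their first derivatives in $u$ and $v$. We have
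$$\hat F_u=\operatorname{Ad}(D\Theta)Y(u,0),\qquad \hat F_v=\operatorname{Ad}(D)X_d.$$
Hence $\hat F_{vv}=O(1)$ and
$$\hat F_{uu}=\frac{2\pi N}{r}\operatorname{Ad}(D\Theta)(-\sin\phi\;Y_1+\cos\phi\;Y_2)+O(1).$$
The bivector $\operatorname{Ad}(D\Theta)(-\sin\phi\;Y_1+\cos\phi\;Y_2)$ forms a null frame with each of $\hat F_u$ and $\hat F_v$. Its image under $\pi^+$ is therefore normal to $f^+$ and has length $|f^+_u|$, which is bounded above and below. Since $r$ is bounded, $|H|\to\infty$ uniformly as $N\to\infty$. This proves Main Theorem 1. ∎

## 7. Embedded tori have no Bonnet mate

**Lemma 5.** *Let $f$ be a smooth embedding of a closed connected surface $\Sigma$ in $\mathbb R^3$. Every smooth $\psi:\Sigma\to\mathbb H$ with $df\wedge d\psi=0$ is constant.*

*Proof.* Orient $\Sigma$ by the outer normal $\nu$, and define $\mathcal B$ by $df\wedge d\psi=(\mathcal B\psi)\,dA$. Applying Stokes' theorem to $\bar\varphi\,df\,\psi$ shows that $\mathcal B$ is symmetric for the real $L^2$ product.

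Let $\mathcal D=\mathbf i\,\partial_1+\mathbf j\,\partial_2+\mathbf k\,\partial_3$, so that $\mathcal D^2=-\Delta$. Let $\Psi$ be $\mathcal D$ applied to the Newtonian single layer potential with density $\nu\psi$. By classical potential theory:

- $\mathcal D\Psi=0$ off $\Sigma$, and $\Psi=O(|x|^{-2})$ at infinity.
- $\Psi$ is smooth up to $\Sigma$ from either side.
- Its inner and outer boundary values satisfy $\psi_{\rm in}-\psi_{\rm out}=\pm\psi$.

Multiplying $\mathcal D\Psi=0$ on the left by $\nu$ gives $\partial_\nu\Psi=-\mathcal B\Psi$ on either side of $\Sigma$. Since $\Psi$ is harmonic, Green's formula yields
$$\langle\mathcal B\psi_{\rm in},\psi_{\rm in}\rangle=-\int_{\rm inside}|\nabla\Psi|^2,\qquad \langle\mathcal B\psi_{\rm out},\psi_{\rm out}\rangle=\int_{\rm outside}|\nabla\Psi|^2 .$$
By hypothesis $\mathcal B\psi_{\rm in}=\mathcal B\psi_{\rm out}$. By the symmetry of $\mathcal B$, the two left sides are then equal. So both integrals vanish, and $\psi$ is constant. ∎

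*Proof of Main Theorem 2.* Write $\Sigma=\mathbb C/\Lambda_0$ conformally and put $f=f^+$. Let $Q^\pm dz^2$ be the Hopf differentials. The Codazzi equation shows that $Q^+-Q^-$ is holomorphic. The Gauss equation gives $|Q^-|=|Q^+|$, so $Q^+-Q^-$ is bounded and hence constant. Both fundamental forms of $f^-$ are therefore $\Lambda_0$-periodic.

Write $df^-=\bar T\,df\,T$ with $T:\mathbb C\to S^3$. By Bonnet's theorem, each translation by $\gamma\in\Lambda_0$ changes $f^-$ by a rigid motion. So
$$T(\cdot+\gamma)=T\chi(\gamma)$$
for a homomorphism $\chi:\Lambda_0\to S^3$. Lemma 1 gives $df\wedge dT=0$. If $\chi$ is trivial, Lemma 5 shows that $T$ is constant.

Suppose that $\chi$ is non-trivial. The form $df\,T$ is closed, so it has a primitive $P$, and
$$P(\cdot+\gamma)=P\chi(\gamma)+b(\gamma)$$
with constants $b(\gamma)$. The affine maps $x\mapsto x\chi(\gamma)+b(\gamma)$ of $\mathbb H$ commute. One with $\chi(\gamma)\ne1$ has a unique fixed point, which is then fixed by all. After adding a constant to $P$ we thus have $b=0$. The function
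$$\psi=f+T\bar P$$
is then $\Lambda_0$-periodic. From $d\bar P=-\bar T\,df$ we get $d\psi=dT\,\bar P$, and therefore $df\wedge d\psi=0$.

By Lemma 5, $dT\,\bar P=0$. The map $P$ is an immersion, so its zeros are isolated and $dT=0$. Thus $T$ is constant in either case, and $f^-$ is congruent to $f^+$.

Finally, an immersed torus whose image is an embedded surface is a covering of an embedded torus. This gives the last assertion. ∎

## 8. Concluding remarks

In genus one, regular homotopy and approximate shape place no restriction on a Bonnet pair, whereas embeddedness of a single member excludes it. Both proofs use genus one essentially, and we do not know the answers to the following questions.

**Question 1 (Higher genus).** Does Main Theorem 1 hold for every closed oriented surface of genus at least two? There the difference of the Hopf differentials has zeros, and the finite dimensional reduction of Section 5 does not extend across them. An approach to existence in higher genus is proposed in [10].

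**Question 2 (One embedded member).** Can a closed embedded surface of higher genus have an immersed mate? The twisted periods $b(\gamma)$ of Section 7 can then no longer be removed by adding a constant.

**Question 3 (Constant mean curvature).** Are there compact Bonnet pairs of constant mean curvature? This is Question 4 of [3]. Our construction makes $|H|$ large but does not make it constant.

## Appendix. Approximation by potentials of finite type

The first half of the proof below is Pöschel's method of adapted Fourier coefficients [17]; see also [7] for related estimates. We include it because we need continuity in parameters and preservation of a symmetry.

**Lemma 6.** *Consider a compact continuous family of periodic complex $L^2$ functions $U$, with continuously varying periods and with $U(-v)=\overline{U(v)}$. It can be approximated uniformly in $L^2$ by a continuous family with the same periods and the same symmetry, such that for each member (6) has a non-zero periodic solution that is polynomial in $t$.*

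*Proof.* The system $\Psi_v=\Psi\,(E_-+(U+t)E_+)$ is equivalent to $2y''+(U+t)y=0$. After rescaling we may consider
$$y''+\lambda y=Uy,\qquad U=\sum_kU_ke^{2ikv}.$$
The symmetry says that all $U_k$ are real. Suppose that the family lies in the ball $\|U\|<R$. We work on the complex ball $\|U\|<4R$.

*Closing the high gaps.* In $L^2(\mathbb R/2\pi\mathbb Z)$, let $\Pi$ be the projection onto the span of $e^{\pm ikv}$. For $|\lambda-k^2|\le k/2$, the operator $\mathcal G=(\partial^2+\lambda)^{-1}(1-\Pi)$ has norm $O(1/k)$ from $L^2$ to $L^\infty$, because
$$\sum_{|l|\ne k}|k^2-l^2|^{-2}=O(k^{-2}).$$
So $\mathcal M=(1-U\mathcal G)^{-1}U$ is defined for $k\ge k_0$. For $y_0$ in the range of $\Pi$, the function $y_0+\mathcal G\mathcal My_0$ solves the equation exactly when
$$(\lambda-k^2)y_0=\Pi\mathcal My_0.$$

The operator $\mathcal M$ is symmetric for the bilinear form $\int y_1y_2$. Hence the two diagonal entries of $\Pi\mathcal M\Pi$ are equal to one function $a_k(\lambda)=U_0+O(1/k)$. The off-diagonal entries are $U_{\pm k}+O(1/k)$. By Rouché's theorem, $\lambda=k^2+a_k(\lambda)$ has a unique solution $\lambda_k=k^2+O(1)$ in the disc, and it depends holomorphically on $U$.

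Define $\mathcal F(U)$ by replacing $U_{\pm k}$, for each $k\ge k_0$, with the off-diagonal entries at $\lambda_k$. The map $\mathcal F$ is holomorphic and preserves real coefficients. It satisfies $\|\mathcal F(U)-U\|=O(k_0^{-1/2})$.

For large $k_0$, Cauchy's estimate makes $\mathcal F-\mathrm{id}$ a contraction on the ball of radius $3R$. So $\mathcal F$ has a Lipschitz inverse on the ball of radius $2R$, which also preserves real coefficients.

Let $U^{(n)}$ be the inverse image of the truncation of $\mathcal F(U)$ to $|k|\le n$, where $n\ge k_0$. It depends continuously on $U$ and converges to $U$ uniformly on compact sets. For $U^{(n)}$ and $k>n$, every $y_0$ gives a solution at $\lambda_k$. These solutions involve only frequencies congruent to $k$ modulo $2$. So the monodromy over the period $\pi$ equals $(-1)^kI$ at $\lambda_k$.

*The polynomial solution.* Let $C(v;\lambda)$ be the trace-free part of the monodromy of $U^{(n)}$ based at $v$. It is a non-zero periodic solution of (6). It is entire in $\lambda$ and vanishes at all $\lambda_k$ with $k>n$. By the basic estimates for Hill's equation [18, Chapter 1],
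$$C=O\big(|\lambda|^{1/2}e^{\pi|\operatorname{Im}\sqrt\lambda|}\big).$$
Put $S(\lambda)=\prod_{k>n}(\lambda_k-\lambda)/k^2$. Since $\lambda_k=k^2+O(1)$, comparison with the product for the sine gives
$$|S(\lambda)|\ge\mathrm{const}\cdot|\lambda|^{-n-1/2}e^{\pi|\operatorname{Im}\sqrt\lambda|}$$
on the circles $|\lambda|=(l+\frac12)^2$ with $l$ a large integer. By Liouville's theorem, $C/S$ is a polynomial of degree at most $n+1$. ∎
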